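\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cost}{\operatorname{cost}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[A quadratic bound in Waring's problem for forms]{A quadratic bound in Waring's problem for integral quadratic and hermitian forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11E12, 11E25, 11E39}
\keywords{Waring's problem, sums of squares, sums of norms}

\begin{abstract}
We prove that every sum of squares of integral linear forms in $n$ variables is a sum of $O(n^2)$ such squares. This replaces a bound of Beli, Chan, Icaza and Liu which is exponential in $\sqrt n$. The same estimate holds for sums of norms over the integers of an imaginary quadratic field. No assumption on the class number is needed, and the constant does not depend on the field.
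\end{abstract}

\maketitle

\section{Introduction}

In 1930 Mordell \cite{Mo} proposed to extend Lagrange's theorem on four squares from integers to quadratic forms. The resulting problem asks for the least number $g_\Z(n)$ of squares of integral linear forms which suffices for every $n$-ary form that is a sum of such squares at all. Mordell and Ko \cite{Ko} found that $g_\Z(n)=n+3$ for $n\le5$, and Kim and Oh \cite{KO97} that $g_\Z(6)=10$. For the ring of integers $\mathcal O$ of an imaginary quadratic field, $g^*_{\mathcal O}(n)$ is defined in the same way, with hermitian forms and norms in place of quadratic forms and squares.

Icaza \cite{Ic} bounded $g_\Z(n)$ for all $n$, and Kim and Oh \cite{KO05} obtained an exponential bound. Beli, Chan, Icaza and Liu \cite{BCIL} proved that
$$g_\Z(n)=O\big(e^{(4+2\sqrt2+\varepsilon)\sqrt n}\big),$$
with a similar estimate for $g^*_{\mathcal O}(n)$ when the class number is 1. Bounds of this shape were extended to other number rings in \cite{CI} and \cite{KrY}, and we know of no better published ones. We shall prove the following.

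\begin{thm}\label{main}
There is an absolute constant $C$ such that
$$g_\Z(n)\le Cn^2\qquad\text{and}\qquad g^*_{\mathcal O}(n)\le 4Cn^2$$
for all $n\ge1$ and for the ring of integers $\mathcal O$ of every imaginary quadratic field.
\end{thm}

Thus a bounded number of squares per coefficient is always enough. We have not tried to optimize $C$, and we do not prove a matching lower bound.

We show that a sum of $An^2$ squares can be shortened if $A$ is a large constant. As in \cite{BCIL}, we set aside a reserve, approximate the rest of the form by few squares, and let the reserve absorb the error through diagonal dominance. Here, however, the minimum of the form may be small. The error can carry about $n^2\log n$ bits of information, and only $O(n^2)$ squares are available. Both the approximation and the absorption must therefore gain a factor $\log n$.

Section \ref{tools} contains the rounding tools, and Section \ref{bounded} reduces the problem to linear forms of polynomial size. In Section \ref{relations} we select three quarters of these forms, among which the linear relations are evenly distributed. The approximation is carried out in Section \ref{approx} and the absorption in Section \ref{absorb}. Section \ref{results} completes the proof and extends it to arbitrary orders.

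Throughout, $N=An^2$, where $A$ is a large integer and $n$ is large in terms of $A$. Constants in $O(\cdot)$ are absolute; in particular \emph{they do not depend on $A$}. We write $X\lesssim Y$ for $X\le(\log n)^{O(1)}Y$, also for positive semidefinite operators, whose order is denoted by $\preceq$. An event holds \emph{with high probability} (whp) if its failure probability decays faster than every power of $n$. We write $x^2$ for $x\otimes x$, and $\|\cdot\|$ for the operator norm. Finally, $P$ is the largest power of $2$ not exceeding $n^{1/10000}$.

\section{Rounding in lattices}\label{tools}

All Euclidean spaces below have dimension $n^{O(1)}$. A random vector $X$ is \emph{$K$-subgaussian} if $\Ex e^{\langle t,X\rangle}\le e^{K^2|t|^2}$ for all $t$; matrices are regarded as vectors for this purpose. The parameter of a sum is at most the sum of the parameters. Whp $|\langle t,X\rangle|\lesssim K|t|$ for a given $t$, and $\|X\|\lesssim K\sqrt{a+b}$ if $X$ is an $a\times b$ matrix. We use five known results.

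\begin{enumerate}
\item[(T1)] \cite{RS} If all sublattices of a lattice $\Gamma$ of rank $d$ have covolume at least 1, then $\sum_{y\in\Gamma}e^{-\pi t^2|y|^2}\le\frac32$ for $t=10(\log d+2)$.
\item[(T2)] \cite{BDGL} Given $x_i\in\R$ and vectors $v_i$ of length at most 1, there are random $x_i'\in\{\lfloor x_i\rfloor,\lceil x_i\rceil\}$ such that $\sum(x_i-x_i')v_i$ is $O(1)$-subgaussian.
\item[(T3)] \cite{KLS} Given $x_i\ge0$ and vectors $v_i$, there are integers $x_i'\ge0$ with $\|\sum(x_i-x_i')v_i^2\|\le4\|\sum x_i|v_i|^2v_i^2\|^{1/2}$. (Apply their theorem to the unbiased rounding of $x_i$, whose variance is at most $x_i$.)
\item[(T4)] \cite{Tr} If $Y$ is a sum of independent positive semidefinite operators of norm at most $b$, then whp $\|Y-\Ex Y\|\lesssim b+\sqrt{b\|\Ex Y\|}$ and $\pm(Y-\Ex Y)\preceq\frac12(\Ex Y+b\log^2n\cdot I)$. (These follow from the matrix Bernstein inequality, the second after normalizing the right side to be scalar.)
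\item[(T5)] \cite{Bo} If $X$ is a sum of independent centered vectors of length at most $b$ and has covariance $\Sigma$, then whp $|X|-2\sqrt{\operatorname{tr}\Sigma}\lesssim b+\sqrt{\|\Sigma\|}$.
\end{enumerate}

We write $\vol$ for covolume, with $\vol(0)=1$. A quotient of a lattice by a primitive sublattice is identified with the corresponding orthogonal projection.

\begin{defn}
A lattice is \emph{$\theta$-fine} if, for every $k$, each of its quotients of rank $k$ has covolume at most $\theta^k$.
\end{defn}

The next lemma belongs to the theory of the canonical filtration \cite{Gr}.

\begin{lem}\label{fine}
\begin{enumerate}
\item A homomorphism of lattices of norm at most $K$ maps $\theta$-fine lattices onto $K\theta$-fine lattices.
\item Inside a given lattice, a $\theta$-fine sublattice remains $\theta$-fine when we add to it another $\theta$-fine sublattice, or a vector at distance at most $\theta$ from its span.
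\item Each lattice $\Gamma$ has a largest $\theta$-fine sublattice $\Gamma_\theta$. It is primitive, and $\Gamma/\Gamma_\theta$ has no nonzero $\theta$-fine sublattice. In particular, nonzero vectors of $\Gamma/\Gamma_\theta$ are longer than $\theta$.
\end{enumerate}
\end{lem}
\begin{proof}
A quotient of the image is the bijective image of a quotient under a map of norm at most $K$, which gives (1). Enlarging a lattice by a finite index preserves $\theta$-fineness. If $\Gamma'$ and $\Gamma/\Gamma'$ are $\theta$-fine, then so is $\Gamma$: any quotient of $\Gamma$ is an extension of a quotient of $\Gamma/\Gamma'$ by the saturated image of $\Gamma'$, and covolumes multiply. These facts give (2) and (3).
\end{proof}

\begin{lem}\label{round}
If $\Gamma$ is $\theta$-fine and $x\in\R\Gamma$, there is an $O(\theta\log n)$-subgaussian random vector with values in $x+\Gamma$.
\end{lem}
\begin{proof}
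We use Gaussian smoothing, as in \cite{MR}. Take $\theta=1$, so that (T1) applies to the dual of $\Gamma$. Let $\gamma$ be the probability density proportional to $e^{-\pi|y|^2/t^2}$, and put $\bar\gamma(y)=\vol(\Gamma)\sum_{v\in\Gamma}\gamma(y+v)$. Poisson summation gives $\bar\gamma\ge\frac12$. So $\gamma/\bar\gamma$ is a symmetric probability density bounded by $2\gamma$, and is therefore $O(t)$-subgaussian. It is uniform modulo $\Gamma$. Hence two vectors $y,y'$ with this density can be coupled so that $y'-y\in x+\Gamma$.
\end{proof}

\section{Reduction to bounded coefficients}\label{bounded}

From now on, a square is the square of an integral linear form.

\begin{lem}\label{large}
Let $r\le n$ and $n^{30}\le d_1\le\dots\le d_r$. An integral symmetric $r\times r$ matrix $H$ with $H\succeq\frac1{2n}\operatorname{diag}(d_j)$ and $H_{jj}\le n^{O(n)}d_j$ is the Gram matrix of a sum of $O(n^2)$ squares.
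\end{lem}
\begin{proof}
Let $q=\lfloor d_1^{1/4}\rfloor$, and take $k$ maximal with $1+q^2+\dots+q^{2k}\le H_{11}$. Then $k=O(n)$, and $H_{11}=|a|^2$ for an integral vector $a$ consisting of $1,q,\dots,q^k$ and four entries in $[0,q^{k+1})$. Expansion in base $q$ shows that $a^\perp$ is spanned by integral vectors of length $O(q\sqrt n)$. Hence there are $z_j\in\Z^{k+5}$ with $\langle a,z_j\rangle=H_{1j}$ at distance at most $qn^2$ from $\R a$.

Subtract from the form the sum of $k+5$ squares $|t_1a+\sum_{j>1}t_jz_j|^2$. What remains does not involve $t_1$. Its matrix differs from the Schur complement of $H_{11}$ by a matrix of norm at most $q^2n^5\le d_1/n^3$. So it satisfies the hypotheses with $\frac1{2n}$ decreased by $n^{-3}$, and the step can be performed $r$ times.
\end{proof}

\begin{prop}\label{reduce}
Let $L\subseteq\Z^N$ have rank at most $n$. There are a subspace $F'\subseteq\R^N$, spanned by $O(n)$ integral vectors of length $n^{O(1)}$, and a homomorphism $\varphi:L\to F'\cap\Z^N$ such that $|x|^2-|\varphi(x)|^2$ is a sum of $O(n^2)$ squares on $L$.
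\end{prop}
\begin{proof}
Start with $F=0$, and let $\pi$ always be the projection onto $F^\perp$. As long as possible, adjoin to $F$ a vector $x\in L$ with $0<|\pi x|\le n^{20}$, or a vector $x\in\Z^N$ with $0<|\pi x|\le1/n$. There are at most $n$ steps of the first kind. The product of all the lengths $|\pi x|$ is at least 1, so there are at most $20n$ steps of the second kind. In the end $F\cap\Z^N$ has covering radius $n^{O(1)}$.

By the transference theorems \cite{Ba}, the dual $F^\perp\cap\Z^N$ of $\pi(\Z^N)$ has covering radius at most $n^4$, and the successive minima of the dual of $\pi(L)$ are at most $n^{-19}$. Choose a basis $b_1,\dots,b_r$ of the latter dual whose lengths are at most $n$ times its successive minima, and put $d_j=|b_j|^{-2}\ge n^{36}$. Let $x_1,\dots,x_r\in L$ project to the dual basis of $\pi(L)$. Since $d_j\langle b_j,y\rangle^2\le|y|^2$, the Gram matrix of the $\pi x_j$ dominates $\frac1n\operatorname{diag}(d_j)$. Minkowski's second theorem and Hadamard's inequality give $|\pi x_j|^2\le n^{O(n)}d_j$.

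Let $\varphi$ fix $L\cap F$, and choose $\varphi(x_j)\in x_j+(F^\perp\cap\Z^N)$ with $|\pi\varphi(x_j)|\le n^4$. Lemma \ref{large} applies to $|x|^2-|\varphi(x)|^2=|\pi x|^2-|\pi\varphi(x)|^2$. Reducing the $\varphi(x_j)$ modulo $F\cap\Z^N$ shows that $F'=F+\R\varphi(L)$ is as required.
\end{proof}

\section{Lattices of relations}\label{relations}

Fix $F'$ as in Proposition \ref{reduce}, and let $\ell_1,\dots,\ell_N$ be the coordinate forms on $F'\cap\Z^N$. A \emph{word} is a formal integral combination of the symbols $\ell_i$, and its \emph{size} is the sum of the absolute values of its coefficients. We use the same letter for a word and the linear form it defines. For a family $U$ of words and $c\in\Z^U$, let $cU$ be the linear form $\sum c_uu$, and let
$$R(U)=\{c\in\Z^U:cU=0\}.$$
Our families will consist of $n^{O(1)}$ words of size $n^{O(1)}$. The norm on $\R^U$ is the standard one unless we say otherwise.

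Given weights $1\le\sigma_u\le n$, the \emph{weighted norm} on $\R^U$ is $(\sum c_u^2/\sigma_u^2)^{1/2}$. Using it to compute covolumes, we put
$$\Psi(U)=\sum_{u\in U}\log\sigma_u+\min_{M\subseteq R(U)}\log\vol(M).$$

\begin{lem}\label{psi}
We have $0\le\Psi(U)=O(n\log n)$. Adjoining a word $u$ of weight $\sigma$ increases $\Psi$ by an amount $\Delta\in[0,\log\sigma]$, which is nondecreasing in $\sigma$.

If $\Delta<\log\sigma$, then $cU=qu$ for some $c\in\Z^U$ and integer $q\ge1$ with $q^2+\sigma^2d^2\le e^{2\Delta}$. Here $d$ is the distance from $c$ to the span of an $e^\Delta$-fine sublattice of $R(U)$, all in the weighted norm. Moreover, if $\sigma\ge2$, halving $\sigma$ decreases $\Delta$ by at least $\frac12\log\frac{q^2+\sigma^2d^2}{q^2+\sigma^2d^2/4}$.
\end{lem}
\begin{proof}
Let $M'\subseteq R(U\cup\{u\})$ and $M=M'\cap\Z^U$. Either $M'=M$, or $M'=M+\Z(qe_u-c)$ with $q\ge1$. In the second case $\sigma\vol(M')=\vol(M)\sqrt{q^2+\sigma^2d^2}$, where $d$ is the distance from $c$ to $\R M$. This gives the assertions about $\Delta$ when $M'$ is taken to be a minimizer. Indeed, $\log\vol(M)$ is then within $\Delta$ of the minimum for $U$, so every quotient of $M$ has covolume at most $e^\Delta$. It also gives $\Psi\ge0$.

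For the upper bound take $M=R(U)$. By duality, $\vol(M)\prod\sigma_u$ is the covolume of $\Z^U\cap R(U)^\perp$ for the norm $(\sum\sigma_u^2y_u^2)^{1/2}$. The vectors $(u(x))_{u\in U}$, where $x$ runs over the $O(n)$ short vectors spanning $F'$, generate a sublattice of finite index. So this covolume is $n^{O(n)}$.
\end{proof}

Now let all weights equal some $Q\ge9$, and let $\pi$ be the projection of $\R^U$ orthogonal to $R(U)_{Q^2}$, in the standard norm. Say that $u$ is \emph{near} $U$ if $cU=qu$ with $1\le q\le\sqrt Q$ and $|\pi c|\le\sqrt Q$. In that case let $q(u)$ be the least such $q$, and put $\lambda(u)=\pi c/q$.

\begin{lem}\label{near}
The vector $\lambda(u)$ is well defined, and $\lambda(u+u')=\lambda(u)+\lambda(u')$ if all three words are near $U$. Adjoining $u$ increases $\Psi$ by at least $\log q(u)$ if $u$ is near $U$, and by at least $\log\sqrt Q$ otherwise.
\end{lem}
\begin{proof}
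After clearing denominators, a failure of either of the first two claims gives a nonzero vector of $\pi R(U)$ of length at most $3Q^{3/2}\le Q^2$. This contradicts Lemma \ref{fine}(3). If $\Delta\le\log\sqrt Q$, then the lattice in Lemma \ref{psi} is $Q^2$-fine in the standard norm, so $u$ is near $U$ and $q(u)\le e^\Delta$.
\end{proof}

\begin{defn}
Take $Q=\log n$. A \emph{chain} in a family $V$ of the $\ell_i$ is a sequence $U=(u_1,u_2,\dots)$ of distinct words $2^j\ell$ with $\ell\in V$ and $1\le2^j\le P^{400}$. The term $u_i$ is \emph{tame} if it is near $(u_1,\dots,u_{i-1})$, with $q(u_i)\ge2$ and $|\lambda(u_i)|\le1/P$. Put $q_i=q(u_i)$ for tame terms and $q_i=\sqrt Q$ for the others. Let $\cost(U)=\sum\log q_i$, and let $\cost_\ell(U)$ be the part of this sum contributed by multiples of $\ell$.
\end{defn}

Note that $\cost_\ell(U)\lesssim1$. Put $p=C_1n\log n/N$, where $C_1$ is a large absolute constant. A \emph{$p$-sample} of a set contains each element independently with probability $p$. A \emph{large sample} is the disjoint union of two independent $(p\log^2n)$-samples. Whp a large sample of the $\ell_i$ has $\lesssim n$ members.

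The next proposition is in the spirit of the row reweighting in \cite{CL}.

\begin{prop}\label{select}
There are a set $S$ of at least $3N/4$ of the symbols $\ell_i$ and weights $\sigma_\ell\in\{2,4,\dots,P\}$, $\ell\in S$, with the following properties.
\begin{enumerate}
\item Let $\ell\in S$ and let $W$ be a $p$-sample of $S$. With probability at least $\frac12$ we have $\ell=cW$ for some $c\in\Z^W$ at distance at most $1/(\sigma_\ell\sqrt{\log n})$ from the span of $R(W)_2$, all in the weighted norm.
\item In a large sample $V$ of $S$ one can choose a random chain $U$ such that $\Ex\cost_\ell(U)\le p$ for all $\ell\in S$, the expectation including the choice of $V$. Always $\cost(U)=O(n\log n)$, and every $\ell\in V$ is near $U$ with $q(\ell)=1$ and $|\lambda(\ell)|\lesssim P^{-400}$.
\end{enumerate}
\end{prop}
\begin{proof}
For $\sigma\in\{1,2,4,\dots,P\}^N$ let $S=\{\ell:\sigma_\ell>1\}$, and let $\Phi(\sigma)$ be the mean of $\Psi$ on a weighted $p$-sample of $S$. Let $\Theta(S)$ be the maximum of $\Ex[\Psi(U)-\frac14\cost(U)]$ over all randomized choices of a chain $U$ in a large sample of $S$, subject to $\Ex\cost_\ell(U)\le p$ for every $\ell$. Here chains have all weights equal to $Q=\log n$. Both $\Phi$ and $\Theta$ are nonnegative, nondecreasing and $O(n\log n)$.

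With $\varepsilon=1/100$, choose $\sigma$ to minimize
$$\Phi(\sigma)+\Theta(S)+\frac{\varepsilon p}{\log n}\sum_\ell\log\frac P{\sigma_\ell}.$$
Comparison with $\sigma=(P,\dots,P)$ gives $N-|S|=O(n\log n/p)$, which is at most $N/4$ for large $C_1$. By minimality, deleting an element of $S$ decreases each of $\Phi$ and $\Theta$ by at most $\varepsilon p$, and halving its weight decreases $\Phi$ by at most $\varepsilon p/\log n$.

(1): Apply Lemma \ref{psi} to $W\setminus\{\ell\}$ and $\ell$. We have $\Ex\Delta\le\varepsilon$, so $\Delta\le0.1$ with probability at least $0.9$. On this event $q=1$ and $\sigma_\ell d\le1$, and halving $\sigma_\ell$ decreases $\Delta$ by at least $\sigma_\ell^2d^2/5$. By Markov's inequality, the part of the event where $\sigma_\ell^2d^2>1/\log n$ has probability at most $5\varepsilon$.

(2): The number $\Theta(S)$ is the value of a finite linear program. By duality there are $y_\ell\ge0$ with
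$$\Theta(S)=\Ex\max_U\Big[\Psi(U)-\sum_\ell(\tfrac14+y_\ell)\cost_\ell(U)\Big]+p\sum_\ell y_\ell,$$
and an optimal choice uses only chains attaining the inner maximum. Weak duality gives $\Theta(S\setminus\{\ell\})\le\Theta(S)-py_\ell$, so $y_\ell\le\varepsilon$.

Let $U$ attain the maximum. Comparison with the empty chain gives $\cost(U)\le4\Psi(U)$. Terms of $U$ are near $U$ with $q=1$. Any other permitted word $2^j\ell$ is also near $U$, since otherwise appending it would increase the bracket, by Lemma \ref{near}. Thus $\lambda(P^{400}\ell)=P^{400}\lambda(\ell)$, and $|\lambda(\ell)|\le\sqrt Q\,P^{-400}$. Finally, if $q(\ell)\ge2$, then appending $\ell$ as a tame term would increase the bracket.
\end{proof}

Fix $S$ and $\sigma$, and put
$$a_\ell=P/\sigma_\ell,\qquad\hat\ell=\ell/a_\ell,\qquad\tau=\frac{\log n}{6p}=\frac{An}{6C_1}.$$
We now construct the space in which errors will be measured. It remembers enough about a word to control its coefficients on a large sample.

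\begin{prop}\label{lift}
There is a quotient $\cE$ of $\R^S$, of dimension $O(n)$, with an inner product for which
\begin{equation}\label{iso}
|\hat\ell|\le1\quad(\ell\in S),\qquad\sum_{\ell\in S}\hat\ell^2=\tau I,
\end{equation}
and with the following property. For a large sample $V$ of $S$, let $\pi_V$ be the projection orthogonal to $R(V)_{P^3}$. Whp there is a homomorphism $c_V:\Z^S\to\Z^V$, with $c_V(b)V=b$ as linear forms, such that $\lambda_V=\pi_Vc_V$ factors through $\cE$ and $|\lambda_V(\ell)|\le P$ for $\ell\in S$. If $V'$ is an independent large sample, then whp $\lambda_V$ has norm $\lesssim P$ on $\R^{V'}$.
\end{prop}
\begin{proof}
Take $n^2$ independent $p$-samples $W_i$. Whp each $\ell$ belongs to at most $2pn^2$ of them, and has a vector $c_{\ell,i}$ as in Proposition \ref{select}(1) for at least $n^2/3$ of them. For each such pair put
$$\Gamma_{\ell,i}=R(W_i)_2+\Z(e_\ell-c_{\ell,i})\subseteq\Z^{W_i\cup\{\ell\}},$$
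where $R(W_i)_2$ refers to the weighted norm. This lattice of relations is $2P$-fine in the standard norm. Let $\cE$ be the quotient of $\R^S$ by the span of all $\Gamma_{\ell,i}$.

For a linear functional $x$ on $\cE$, the Cauchy--Schwarz inequality gives $\sigma_\ell^2x(\ell)^2\le(\log n)^{-1}\sum_{u\in W_i}\sigma_u^2x(u)^2$. Averaging over $i$, we get $x(\hat\ell)^2\le\tau^{-1}\sum_{u\in S}x(\hat u)^2$. So the inner product defined by the equality in \eqref{iso} satisfies the inequalities there. Taking traces gives $\dim\cE\le N/\tau=6C_1n$.

Let $V_1,V_2$ be the two halves of $V$. We may regard $V_1$ as containing $\lfloor\log^2n\rfloor$ independent $p$-samples. Hence whp each $\ell\in S$ equals $c_V(\ell)V_1$ for some $c_V(\ell)\in\Z^{V_1}$ whose weighted projection $\mu(\ell)$ orthogonal to $R(V_1)_2$ has weighted length at most $1/\sigma_\ell$. By Lemma \ref{fine}, the lattice $R(V)_{P^3}$ contains $R(V_1)_2$ and all $e_v-c_V(v)$, $v\in V_2$. Modulo its span we therefore have $c_V(\ell)\equiv\mu(\ell)$ and $\mu(v)\equiv e_v$. In particular $|\lambda_V(\ell)|\le P$.

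Let $V'$ be an independent $p$-sample or large sample. Applying (T4) to $V'$ and to $V_2$, we find that whp
$$\sum_{u\in V'}\sigma_u^2\mu(u)^2\lesssim I+\sum_{v\in V_2}\sigma_v^2\mu(v)^2$$
on the weighted space $\R^{V_1}$. Hence, modulo the span of $R(V)_{P^3}$, the map $c_V$ sends the weighted unit ball of $\R^{V'}$ into a weighted ball of radius $\lesssim1$ in $\R^V$. So $\lambda_V$ has standard norm $\lesssim P$ on $\R^{V'}$, and also on $\R^{V'\cup\{\ell\}}$.

Taking $V'=W_i$, we see that $\lambda_V(\Gamma_{\ell,i})$ is a $P^3$-fine sublattice of $\pi_VR(V)$, and so it is zero. Thus $\lambda_V$ factors through $\cE$. By Fubini's theorem we can fix the $W_i$ so that this holds whp over $V$.
\end{proof}

\section{Approximation by squares}\label{approx}

In this section all words belong to $\Z^S$ and are viewed in $\cE$. Put $\beta=1/(100\log n)$, and define $\rho=\rho(\kappa)>0$ by
\begin{equation}\label{rho}
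\rho^2=\frac{\beta^2\tau^3\kappa\log P}{2N}.
\end{equation}
Thus $\rho\lesssim\sqrt{\kappa n}\lesssim\rho$. The factor $\log P$ in \eqref{rho} is the first of our two logarithmic gains.

\begin{lem}\label{cone}
Let $P^{10}\le\kappa\le nP^{-14}$, and let $T$ be a symmetric operator on $\cE$ with $\|T\|\le\rho$. There are real numbers $0\le w_\ell\le18\beta$, and $x_b\ge0$ indexed by words of size $O(\kappa)$, such that
$$\sum_{\ell\in S}w_\ell\ell^2+T=\sum_bx_bb^2,\qquad\Big\|\sum_bx_b|b|^2b^2\Big\|=O(\kappa\beta\tau).$$
\end{lem}
\begin{proof}
It suffices to achieve this with $w_\ell\le9\beta$ and an error of norm at most $\rho/2$ in the identity. For we can then treat the rescaled error in the same way and sum a geometric series.

For each value $a$ taken by the $a_\ell$, we construct a random word. Let $v$ range over $S_a=\{\ell:a_\ell=a\}$ and $u$ over $\{\ell:a_\ell\ge a\}$. Put
$$N_a=|S_a|+\frac N{\log n},\quad k=\Big\lceil\frac\kappa{a^4}\Big\rceil,\quad\omega_u=\frac\kappa{a^2a_u^2N},\quad C_{uv}=\frac{\epsilon_u\langle\hat u,T\hat v\rangle}{\beta\tau^2aa_u},$$
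where $\epsilon_u=\frac12$ if $a_u=a$ and $\epsilon_u=1$ otherwise. Then $\sum_aN_a\le2N$ and $N\omega_u\ge P^6$. By \eqref{iso}, the operators $T_a=\beta\sum C_{uv}(u\otimes v+v\otimes u)$ have norm at most $2\rho$ and sum to $T$, and $\sum\omega_uu^2\lesssim(\kappa/n)I$. By \eqref{iso} and \eqref{rho}, each row and column of $\hat C=(C_{uv}/\sqrt{\omega_u})$ has squared length at most $\frac12\log P$, and $\|\hat C\|^2\lesssim n$.

\emph{The random word.} Let $\mathbf P_0$, with expectation $\Ex_0$, be the law of $y=\sum y_uu$, where the $y_u$ are independent, equal to each of $\pm1$ with probability $\omega_u/2$, and zero otherwise. Obtain $\mathbf P_v$ from $\mathbf P_0$ by independently overwriting $y_u$ with the sign of $C_{uv}$, with probability $|C_{uv}|$. Under $\mathbf P_v$ the mean of $y_u$ is $C_{uv}$. The density $D_v=d\mathbf P_v/d\mathbf P_0$ is a product over $u$. Its $u$-th factor is at most $1+2|C_{uv}|/\omega_u$, has second moment at most $1+2\hat C_{uv}^2$, and has odd part $C_{uv}y_u/\omega_u$. In particular $\Ex_0D_v^2\le P$.

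Let $\zeta$ equal each of the symbols $\pm v$ with probability $1/(4N_a)$, and $0$ otherwise. Given $\zeta=\pm v$, let $\pm y$ have law $\mathbf P_v$; given $\zeta=0$, let $y$ have law $\mathbf P_0$. Then $y$ has a density $D\ge\frac12$ with respect to $\mathbf P_0$, and
$$m:=\Ex[\zeta\mid y]=\frac{\tilde m}D,\qquad\tilde m=\frac1{4N_a}\sum_v\big(D_v(y)-D_v(-y)\big)v.$$
Call $y$ \emph{good} if $Z(y)=N^{-1}\sum_v(D_v(y)^2+D_v(-y)^2)\le P^{11}$, and \emph{bad} otherwise. For good $y$, let $z$ be the sum of $k$ independent samples from the conditional law of $\zeta$ given $y$. For bad $y$, let $z=0$. Our word is $b=y+z$, and we give its distribution the total mass $\nu=2\beta N_a/k$.

\emph{Two estimates.} Let $G=\sum t_vD_v$. The squared $L^2(\mathbf P_0)$-norm of the odd part of $G$ is at most the sum over $u$ of the squared norms of its parts odd in $y_u$. The part odd in $y_u$ is $y_u/\omega_u$ times the average over $y_u$ of $\sum_vC_{uv}t_vD_v$. So the sum is at most $\Ex_0|\hat C(t_vD_v)_v|^2\lesssim nP\sum t_v^2$. Taking $t_v=\langle x,v\rangle$ for $x\in\cE$, we obtain
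\begin{equation}\label{mean}
\tfrac12\Ex m^2\preceq\Ex_0\tilde m^2\lesssim P^3n^{-2}I.
\end{equation}

Next, $\Ex_0[Z\mid y_u]\le2PN^{-1}\sum_v(1+2|C_{uv}|/\omega_u)^2=O(P)$. So under $\mathbf P_0$ the probability that $y$ is bad is $O(P^{-10})$, even given one coordinate. It follows that
$$\Ex_0\Big[1_{\rm bad}\Big(\sum t_uy_u\Big)^2\Big]=O(P^{-5})\qquad\text{if }\sum\omega_ut_u^2=1.$$
Indeed, the sum over the indices with $|t_u|\le1$ has bounded fourth moment, and we use Cauchy--Schwarz. The other indices have $\sum\omega_u\le1$, so the number $J$ of nonzero $y_u$ among them has bounded second moment, even given one coordinate. We bound the square of their sum by $J\sum t_u^2y_u^2$ and apply Cauchy--Schwarz conditionally on $y_u\ne0$. Consequently
\begin{equation}\label{bad}
\Ex_0[1_{\rm bad}\,y^2]\lesssim P^{-5}(\kappa/n)I.
\end{equation}

\emph{The second moment.} If no $y$ were declared bad, $\nu\Ex(y\otimes z+z\otimes y)$ would equal $T_a$. By \eqref{mean} and \eqref{bad}, the difference has norm at most $2\nu k\|\Ex_0[1_{\rm bad}\,y\otimes\tilde m]\|\lesssim\rho/P$.

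The operator $\nu\Ex z^2$ is a combination of the $v^2$ with coefficients in $[0,\beta]$, plus a term of norm at most $\nu k^2\|\Ex m^2\|\lesssim\kappa P^3\lesssim\rho/P$.

Given $\zeta=\pm v$, the $y_u$ are independent with variances at most $\omega_u+|C_{uv}|$. These variances average to at most $2\omega_u$, since $\sum_v|C_{uv}|\lesssim\sqrt{N\omega_u}$. The conditional means $\pm\mu_v=\pm\sum_uC_{uv}u$ satisfy $|\mu_v|^2\lesssim\kappa/n$ and $\sum\mu_v^2\lesssim\kappa I$. They contribute to $\nu\Ex y^2$ a term of norm $\lesssim\kappa/k\le P^4$.

Altogether, up to an error of norm $\lesssim\rho/P$,
\begin{equation}\label{second}
\nu\Ex b^2=T_a+\sum_uw_{u,a}u^2,\qquad0\le w_{u,a}\le\beta\,1_{u\in S_a}+4\beta\frac{N_a}N\frac{a^2}{a_u^2}.
\end{equation}
Summing over $a$ gives the required approximate identity, with $w_\ell\le9\beta$.

\emph{The fourth moment.} We have $\sum_u|C_{uv}|\lesssim\sqrt\kappa$. Hence, given $\zeta$, the covariance of $y$ has trace $O(\kappa/a^2)$ and norm $\lesssim\kappa/n+P^2\sqrt\kappa\lesssim\kappa/P^3$. Given a good $y$, the conditional probabilities of the symbols $\pm v$ have sum of squares $\lesssim P^{11}/N$. So \eqref{iso} gives $|km|^2\lesssim k^2P^{13}/n\lesssim k/P$, and the conditional covariance of $z$ has trace at most $ka^2$ and norm $\lesssim kP^8/\sqrt n$.

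By (T5), whp $|b|^2=O(\kappa/a^2)$. Whp $b$ also has size $O(\kappa)$. We discard the other outcomes, which changes \eqref{second} negligibly. Multiplying \eqref{second} by $O(\kappa/a^2)$ and summing over $a$, we get $\|\sum x_b|b|^2b^2\|=O(\kappa(\beta\tau+\rho))=O(\kappa\beta\tau)$.
\end{proof}

\begin{prop}\label{approxprop}
Let $\frac12\le w_\ell\le1$, and let $T$ be symmetric with $\|T\|\lesssim nP^{-8}$. If $A$ is large enough, then on $\cE$ we have
$$\sum_{\ell\in S}w_\ell\ell^2+T=\sum_{b\in\mathcal B}b^2+\sum_bx_bb^2,$$
where $\mathcal B$ is a family of at most $2N/P$ words, and the last sum involves $O(n^2)$ words of size at most $P^{11}$ with real coefficients $x_b\ge0$.
\end{prop}
\begin{proof}
Apply Lemma \ref{cone} with $\kappa=nP^{-14}$. Omit the words that vanish in $\cE$. If $0<|b|^2<P^3$, replace $b$ by an integral multiple $jb$ with $P^3\le|jb|^2\le4P^3$, and replace $x_b$ by $x_b/j^2$. The fourth moment bound survives, since $\|\sum x_bb^2\|=O(P^2\beta\tau)$.

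By (T3) the $x_b$ can be replaced by nonnegative integers with an error of norm $O(\sqrt{\kappa\beta\tau})$. By \eqref{rho}, the ratio $\rho^2/(\kappa\beta\tau)=\beta\tau^2\log P/(2N)$ is at least a positive absolute constant times $A$. For large $A$ the error is thus at most $\rho/2=\rho(\kappa/4)$.

Repeat with this error in place of $T$ and with $\kappa/4$ in place of $\kappa$. When $\kappa<4P^{10}$, apply Lemma \ref{cone} a last time without rounding. There are at most $\log n$ applications, so at most $18\beta\log n<\frac12$ of each $w_\ell$ is used. Add the unused multiples of the $\ell^2$ to the last sum, and reduce it to $O(n^2)$ terms by Carath\'eodory's theorem. The rounded sums form $\mathcal B$. Its words have $|b|^2\ge P^3$, and the total trace is at most $2NP^2$, so $|\mathcal B|\le2N/P$.
\end{proof}

\section{Absorbing the error}\label{absorb}

An integral symmetric matrix $H$ indexed by a family of words defines the quadratic form $\sum H_{xy}xy$. We call $\sum_y|H_{xy}|$ the \emph{load} of $x$. The following simple case of diagonal dominance should be compared with \cite[Lemma 5.1]{BCIL}.

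\begin{lem}\label{dom}
If each integer $d_x$ is at least the load of $x$, then $\sum d_xx^2+\sum H_{xy}xy$ is a sum of at most $2\sum d_x$ squares.
\end{lem}
\begin{proof}
For each pair $\{x,y\}$ subtract $|H_{xy}|$ copies of $(x\pm y)^2$, with the sign of $H_{xy}$. What is left is diagonal with nonnegative coefficients. The number of squares is at most the trace.
\end{proof}

Say that $U$ \emph{covers} $V$ \emph{with accuracy $\eta$ through} $M\subseteq R(U)$ if each $v\in V$ equals $c_vU$ for some $c_v\in\Z^U$ at distance at most $\eta$ from $\R M$.

\begin{lem}\label{transfer}
Suppose that $U$ covers $V$ with accuracy $\eta\le1$ through a $\theta$-fine lattice $M$. Let $X$ be a $K$-subgaussian matrix with columns in $\Z^V$, where $K\ge1$.
\begin{enumerate}
\item There are random integral matrices $X'$ and $Y$, such that corresponding columns satisfy $xV=x'V+yU$, and $Y$ is subgaussian with parameter $\lesssim K\sqrt\eta+\theta$. Whp each row or column of $X'$ with $m$ entries has sum of absolute values $\lesssim mK\sqrt\eta+\sqrt m$.
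\item Suppose in addition that $U$ is a chain of cost $O(n\log n)$, that $M=R(U)_{Q^2}$, that $K\sqrt\eta\le1/P$, and that $X$ has at most $n$ columns. Then we can arrange that whp $\|Y\|\lesssim\sqrt n$ and $|Y_{ij}|\le q_i^{O(1)}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1): Let $c$ be the matrix with columns $c_v$, and let $\Lambda=\pi c$, where $\pi$ is the projection orthogonal to $M$. Let $\Pi$ be the spectral projection of $\Lambda^t\Lambda$ for the eigenvalues exceeding $\eta$. Then $\|\Lambda(I-\Pi)\|\le\sqrt\eta$. Also $\Pi_{vv}\le\eta$, because $\eta\Pi\preceq\Lambda^t\Lambda$. So whp the entries of $\Pi X$ are $\lesssim K\sqrt\eta$ in absolute value.

Given $X$, round $\Pi X$ to $X'$ by (T2), attaching to the entry $(v,j)$ the vector $2^{-1/2}(e_v,\Lambda e_v/\eta)\otimes e_j$. Then $X'-\Pi X$ is conditionally $O(1)$-subgaussian, and its image under $\Lambda$ is $O(\eta)$-subgaussian. The absolute value is linear between consecutive integers, so the bounds for $X'$ follow. Moreover $Y_0=\Lambda(X-X')$ is $O(K\sqrt\eta)$-subgaussian. The columns of $c(X-X')-Y_0$ lie in $\R M$. Apply Lemma \ref{round} to them independently, obtaining a matrix $Y_1$, and put $Y=Y_0+Y_1$.

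(2): We choose $Y_1$ more carefully, following the nearest plane procedure of \cite{Bab}. Let $F_i$ be the span of $R(u_1,\dots,u_i)_{Q^2}$. For a tame term $u_i$, insert $F_i'=F_{i-1}+\R(e_i-\lambda(u_i))$ between $F_{i-1}$ and $F_i$. This subspace contains a relation whose projection orthogonal to $F_{i-1}$ is $q_i(e_i-\lambda(u_i))$. By Lemma \ref{fine}, the intersections of $M$ with all these subspaces are $Q^2$-fine, and so are their successive quotients.

Round each column in these quotients in turn, starting from the top. In a quotient of rank one, use the mean zero distribution on the two points of the coset next to the origin. In the others use Lemma \ref{round}. A column of $Y_1$ is then a sum of orthogonal pieces, each conditionally subgaussian with parameter $\lesssim1$. Hence $Y$ is subgaussian with parameter $\lesssim1$. This gives the bound for $\|Y\|$, and the bound for $Y_{ij}$ when $q_i=\sqrt{\log n}$.

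Let $u_i$ be tame. The pieces inside $F_{i-1}$ have $i$-th coordinate zero. The piece belonging to $F_i'/F_{i-1}$ contributes at most $q_i$. On the sum of the remaining pieces, the $i$-th coordinate equals the inner product with $\lambda(u_i)$, which whp is $\lesssim1/P$. Therefore whp $|Y_{ij}|\le q_i+1$.
\end{proof}

\begin{lem}\label{few}
Let $V$ be a family of $\lesssim n$ of the $\ell_i$. There is a family $B$ of $O(n)$ words that covers $V\setminus B$ with accuracy $P^{-79}$ through a $P^2$-fine lattice. Each word of $B$ involves at most $\log n$ members of $V$, with coefficients at most $P^{80}$ in absolute value, and each member of $V$ is involved in $O(\log n)$ words of $B$.
\end{lem}
\begin{proof}
Use nearness with $Q=P$, and build a family $U$ as follows. Call a member of $V$ \emph{exhausted} once it is involved in at least $\log n$ words of $U$. A \emph{candidate} is a combination of at most $\log n$ unexhausted members with coefficients in $[-P^{80},P^{80}]$. While some candidate is not near $U$, adjoin it. By Lemmas \ref{psi} and \ref{near} this stops with $|U|=O(n)$, and at most $|U|$ members are exhausted. Now $\lambda$ is additive on the candidates, so $|\lambda(\ell)|\le P^{-79}$ for unexhausted $\ell$.

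Consider the pairs $(\ell,\lambda(\ell))$, with $\ell$ unexhausted and viewed as a linear form. Let $G$ be the group they generate modulo $\{(cU,\pi c):c\in\Z^U\}$. It is finite, and is a quotient of a free abelian group of rank at most $|U|$. Every candidate has order at most $\sqrt P$ in $G$.

The exponent $q$ of $G$ is also at most $\sqrt P$. Otherwise take a minimal set of unexhausted members whose orders have least common multiple exceeding $\sqrt P$. It has at most $\log_2\sqrt P+1$ elements. Some combination of them, with coefficients below $\sqrt P$, has that common multiple as its order. But this combination is a candidate.

For each prime $r\mid q$, let $0\le f_r\le q$ act as the projection onto the $r$-primary part of $G$. Choose unexhausted $\ell_{r,j}$, $j\le|U|$, such that the $f_r\ell_{r,j}$ generate this part. Then the candidates $g_j=\sum_rf_r\ell_{r,j}$ generate $G$. Let $B$ consist of $U$, the $g_j$ and the exhausted members.

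We have $qg_j=c_jU$ with $\pi c_j=q\lambda(g_j)$. Let $M$ be generated by $R(U)_{P^2}$ and the relations $qe_{g_j}-c_j$. It is $P^2$-fine by Lemma \ref{fine}(2), and $e_{g_j}\equiv\lambda(g_j)$ modulo $\R M$. For unexhausted $\ell$, write $(\ell,\lambda(\ell))=(cU,\pi c)+\sum k_j(g_j,\lambda(g_j))$. Then $c+\sum k_je_{g_j}$ represents $\ell$ and is congruent to $\lambda(\ell)$ modulo $\R M$.
\end{proof}

The second logarithmic gain comes from grouping equal patterns, as in the ``four Russians'' method \cite{ADKF}. Put $k=\lfloor\log_3P\rfloor$ and $s=k\lceil\sqrt n/k\rceil$.

\begin{lem}\label{patterns}
Let $U$ be a chain of cost $O(n\log n)$, and let $b_1,\dots,b_s$ be words. Let $Y$ be an integral matrix with $\|Y\|\lesssim\sqrt n$ and $|Y_{ij}|\le q_i^{O(1)}$. Then $2\sum Y_{ij}u_ib_j$ is a sum of $O(ns)$ squares plus a form in the $\ell$ and the $b_j$, in which $\ell$ has load $O(s\cost_\ell(U)/\log n)$ and $b_j$ has load at most $nP^{-190}$.
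\end{lem}
\begin{proof}
Choose $h_i=O(\log q_i)$ with $|Y_{ij}|\le3^{h_i}$. Let the $r_{ij}$ be independent and uniform among the integers of absolute value less than $3^{h_i}/2$. Write $Y_{ij}=r'_{ij}-r_{ij}+3^{h_i}t_{ij}$ with $r'_{ij}$ in the same range. Then $r'_{ij}$ is also uniform, and $t_{ij}\in\{0,\pm1\}$ has mean $3^{-h_i}Y_{ij}$. Expanding $r_{ij}$ and $r_{ij}'$ in base 3 with digits $0,\pm1$, we get
$$\sum_{i,j}Y_{ij}u_ib_j=\sum_\iota m_\iota\ell_\iota\sum_jy_{\iota j}b_j.$$
Here each $i$ gives rise to $2h_i+1$ \emph{items} $\iota$. The word $u_i$ is a multiple of $\ell_\iota$, and the integers $m_\iota\lesssim P^{400}$ take $\lesssim1$ values. The vector $y_\iota\in\{0,\pm1\}^s$ has independent entries, and its mean is $0$ or $3^{-h_i}Y_i$, where $Y_i$ is the $i$-th row. Items from different rows are independent.

Say that two items \emph{conflict} if $|\langle y_\iota,y_{\iota'}\rangle|>s^{3/4}$. We have $\sum_{i'}\langle Y_i,Y_{i'}\rangle^2\lesssim ns$. By Hoeffding's inequality we can therefore fix an outcome in which each item conflicts with $\lesssim n/\sqrt s$ others. Let $g=P^{1000}\le n^{1/10}$. Greedily divide the $O(n\log n)$ items into $\lesssim n/g$ groups of at most $g$ items, each group having no conflicts and a common value $m$ of $m_\iota$.

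Partition $\{1,\dots,s\}$ uniformly at random into blocks of $k$ elements. For each group, each block $J$, and each nonzero $y\in\{0,\pm1\}^J$ up to sign, form the square
$$\Big(m\sum_{j\in J}y_jb_j+\sum_{y_\iota|_J=y}\ell_\iota-\sum_{y_\iota|_J=-y}\ell_\iota\Big)^2,$$
where $\iota$ runs over the group. There are $\lesssim nsP/g$ such squares, and their mixed terms add up to $2\sum Y_{ij}u_ib_j$. It remains to bound the loads of their other terms. The load of $b_j$ is $\lesssim(n/g)P\cdot P^{800}=nP^{-199}$.

The diagonal entry of an item is at most $s/k$. For two items in one group, the entry is the number of blocks on which $y_\iota=y_{\iota'}$, minus the number on which $y_\iota=-y_{\iota'}$. Let $s_\pm$ count the $j$ with $y_{\iota j}=\pm y_{\iota'j}$. The mean of the entry has absolute value
$$\frac sk\,\left|\binom{s_+}k-\binom{s_-}k\right|\Big/\binom sk\le|s_+-s_-|=|\langle y_\iota,y_{\iota'}\rangle|\le s^{3/4}.$$
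A transposition changes the entry by $O(1)$. By Azuma's inequality for a random permutation, some partition makes all these entries at most $2s^{3/4}$ in absolute value. Each item then has load at most $s/k+2gs^{3/4}=O(s/\log n)$. Since $O(\cost_\ell(U))$ items have $\ell_\iota=\ell$, the lemma follows.
\end{proof}

\section{Main results}\label{results}

\begin{prop}\label{key}
If $A$ exceeds a suitable absolute constant and $n$ is large, then the quadratic form $\sum_{\ell\in S}\ell^2$ is a sum of $O(n^2)$ squares, with a constant independent of $A$.
\end{prop}
\begin{proof}
\emph{The reserve.} Take a large sample $V$ of $S$, and let $B$ be given by Lemma \ref{few}. After padding with zero words, split $B$ into $t=O(n/s)$ families $B_\alpha$ of $s$ words each. Take further independent large samples $V_1,\dots,V_t$, with chains $U_\alpha$ as in Proposition \ref{select}(2). With a large absolute constant $C_2$, put
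\begin{align*}
h={}&\lceil nP^{-10}\rceil\sum_{\ell\in V}\ell^2+\lceil nP^{-170}\rceil\sum_{b\in B}b^2+\lceil sP^{-10}\rceil\sum_\alpha\sum_{\ell\in V_\alpha}\ell^2\\
&+\sum_\alpha\sum_{\ell\in S}\Big\lceil\frac{C_2s\cost_\ell(U_\alpha)}{\log n}\Big\rceil\ell^2.
\end{align*}
Whp the sum of the coefficients is $O(n^2)$.

By (T4) and \eqref{iso}, whp $\sum\ell^2\lesssim P^2I$ on $\cE$, where the sum is over any one of our samples. Then $\sum_Bb^2\lesssim P^{162}I$ by Cauchy--Schwarz, so the first line of $h$ has norm $\lesssim nP^{-8}$. In the second line, the expected total coefficient of each $\ell^2$ is $O(tsp/\log n)=O(1/A)$, hence at most $\frac12$. This line is a sum of $t$ independent operators, each whp of norm $\lesssim sP^2$. After a negligible truncation, (T4) shows that whp it differs from its mean by an operator of norm $\lesssim n^{3/4}P^2$.

Fix samples and chains for which all this holds, and for which Proposition \ref{lift} applies to $V$ and to each $V_\alpha$, the latter with $V'=V$.

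\emph{The approximation.} Proposition \ref{approxprop} applies to $\sum_S\ell^2-h$, and yields $\mathcal B$ and numbers $x_b$. The words with $x_b\ne0$ satisfy $|\lambda_V(b)|\le P^{12}$. Round the $x_b$ to integers $x_b'\ge0$ by (T2), using the vectors $P^{-24}\lambda_V(b)^2$. Define an integral symmetric matrix $\Xi$, indexed by $S$, through the formal identity
\begin{equation}\label{total}
\sum_{\ell\in S}\ell^2=\sum_{b\in\mathcal B}b^2+\sum_bx_b'b^2+h+\Xi.
\end{equation}
By Lagrange's theorem, the first two sums on the right need only $O(n^2)$ squares. It remains to prove the same for the form $h+\Xi$.

On $\cE$ we have $\Xi=\sum(x_b-x_b')b^2$. Since $\lambda_V$ factors through $\cE$, the matrix $\lambda_V\Xi\lambda_V^t$ is $O(P^{24})$-subgaussian. The matrices $Z+Z^t$, where $Z$ has columns in $R(V)_{P^3}$, form a $2P^3$-fine lattice. They define the zero quadratic form, and their span contains $c_V\Xi c_V^t-\lambda_V\Xi\lambda_V^t$. So Lemma \ref{round} gives an $O(P^{24})$-subgaussian integral symmetric matrix $H$, indexed by $V$, which defines the same form as $\Xi$.

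\emph{The absorption.} Let $X$ be the part of $H$ above the diagonal. Apply Lemma \ref{transfer}(1), with the cover of Lemma \ref{few}, to the rows of $X$ indexed by $V\setminus B$, and keep the other rows. This writes $\Xi$ as
$$2\sum_{b\in B}b\sum_{v\in V}Y_{bv}v$$
plus a form on $V$ whose loads are whp $\lesssim nP^{-15}$. The integral matrix $Y$ is $O(P^{24})$-subgaussian.

For $b\in B_\alpha$, apply $c_{V_\alpha}$ to the row $Y_b$, and use Lemma \ref{round} on its component in the span of $R(V_\alpha)_{P^3}$. As $\lambda_{V_\alpha}$ has norm $\lesssim P$ on $\R^V$, the linear forms $Y_bV$, $b\in B_\alpha$, are now given by the columns of an integral matrix with rows indexed by $V_\alpha$, which is subgaussian with parameter $\lesssim P^{25}$.

The chain $U_\alpha$ covers $V_\alpha$ with accuracy $\lesssim P^{-400}$, so Lemma \ref{transfer}(2) applies to this matrix. Whp the resulting $X'$ puts loads $\lesssim sP^{-175}$ on $V_\alpha$ and $\lesssim nP^{-175}$ on $B_\alpha$, and the remaining part satisfies the hypotheses of Lemma \ref{patterns}.

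Fix an outcome for which all these bounds hold. Then $\Xi$ is a sum of $O(tns)=O(n^2)$ squares plus a form whose loads do not exceed the corresponding coefficients of $h$, provided $C_2$ is at least the constant of Lemma \ref{patterns}. By Lemma \ref{dom}, $h+\Xi$ is a sum of $O(n^2)$ squares, and \eqref{total} completes the proof.
\end{proof}

To pass from $\Z$ to other rings we use an argument of Kala and Yatsyna \cite{KY} and of Kr\'asensk\'y and Yatsyna \cite{KrY}, who treat the trivial involution.

\begin{prop}\label{rings}
Let $\mathcal O$ be an order in a number field of degree $d$, with an involution $*$, possibly trivial. Every sum of forms $\ell\ell^*$, with $\ell$ an $n$-ary linear form over $\mathcal O$, is a sum of $g_\Z(dn)$ such forms.
\end{prop}
\begin{proof}
Let $f_1,\dots,f_{dn}$ be a $\Z$-basis of the module of linear forms. If $\ell_i=\sum_jX_{ij}f_j$, then $\sum\ell_i\ell_i^*=\sum_{j,k}(X^tX)_{jk}f_jf_k^*$. Now $X^tX=Y^tY$ for an integral matrix $Y$ with $g_\Z(dn)$ rows.
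\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f$ be a sum of $N=An^2$ squares in $n$ variables. By Proposition \ref{reduce}, it is a sum of $O(n^2)$ squares plus the pullback of $\ell_1^2+\dots+\ell_N^2$ from $F'\cap\Z^N$. By Proposition \ref{key}, it is therefore a sum of $N/4+O(n^2)$ squares. The implied constant does not depend on $A$, so we can fix $A$ such that this number is less than $N$ for all large $n$.

Every sum of at least $N$ squares can thus be shortened, and $g_\Z(n)<An^2$ for large $n$. Since $g_\Z$ is nondecreasing, $g_\Z(n)\le Cn^2$ for all $n$ with a suitable $C$. The hermitian bound is the case $d=2$ of Proposition \ref{rings}.
\end{proof}

More generally, Proposition \ref{rings} now gives the bound $Cd^2n^2$ for sums of squares over any order of degree $d$, and for sums of norms over the integers of a CM field of degree $d$. In particular, the Pythagoras number of an order of degree $d$ is at most $Cd^2$.

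\end{document}
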